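\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}

\def\Z{{\mathbb Z}}\def\C{{\mathbb C}}
\def\Hom{{\rm Hom}}\def\tr{{\rm tr}}\def\Sh{{\rm Sh}}\def\dv{{\rm div}}
\def\al{\alpha}\def\be{\beta}\def\sig{\sigma}\def\ep{\varepsilon}\def\la{\lambda}
\def\Proof{\paragraph{Proof.}}
\def\Remark{\paragraph{Remark.}}
\def\done{\hfill$\bullet$\par\medskip}
\let\demph\textbf

\begin{document}

\title{{\bf The relations among large powers of all the conjugates of the generators of an Artin group}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Crisp and Paris proved Tits' conjecture that powers of the standard generators of an Artin group $A$ satisfy only the obvious relations. We prove a theorem of this kind for all the conjugates of the generators at once. For every Artin group and every $N$ above an explicit bound, the subgroup generated by the $N$-th powers of any set of such conjugates is presented by conjugation relations, and an element of this subgroup centralizes a conjugate of a generator only for the obvious reason. This applies in particular to the kernel of the map from $A$ onto a Shephard group. It follows that van der Lek's theorem on parabolic subgroups holds for all Shephard groups with large exponents. We also prove Wise's power alternative, in every Artin group, for pairs in which one element is conjugate to a generator.
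\end{abstract}

\section{Introduction}

Let $\Gamma$ be a Coxeter graph with finite vertex set $S$ and Coxeter matrix $(m_{s,t})$. The \demph{Artin group} $A=A(\Gamma)$ has generators $\sig_s$, for $s\in S$, and relations
\[
\underbrace{\sig_s\sig_t\sig_s\cdots}_{m_{s,t}}=\underbrace{\sig_t\sig_s\sig_t\cdots}_{m_{s,t}}\qquad(s\neq t,\ m_{s,t}\neq\infty).
\]
We write $W$ for the associated Coxeter group, $A_I$ for the subgroup generated by $\{\sig_s:s\in I\}$, and
\[
R=\{g\sig_sg^{-1}: g\in A,\ s\in S\}.
\]
A \demph{system of exponents} is a family of integers $m_r\geq2$, for $r\in R$, which is constant on conjugacy classes. For $Q\subseteq R$, let $K(Q)$ be the subgroup generated by $\{r^{m_r}:r\in Q\}$. We call $Q$ \demph{closed} if it is invariant under conjugation by $K(Q)$. Any $Q$ can be enlarged to a closed set without changing $K(Q)$. The quotient $\Sh=A/K(R)$ is the \demph{Shephard group} with the given exponents.

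Crisp and Paris \cite{CP} proved a conjecture of Tits by showing that, for $Q=\{\sig_s:s\in S\}$, the group $K(Q)$ is the obvious right-angled Artin group. Our subject is $K(Q)$ for an arbitrary $Q$, and above all the normal subgroup $K(R)$. The exponents are fixed before $Q$ is chosen, so they cannot be adjusted to a given finite set as in a ping-pong argument.

The bound on the exponents involves one constant. Let $\kappa=\kappa(\Gamma)$ be the least number of classes of a $W$-invariant equivalence relation on the reflections of $W$ for which distinct commuting reflections are inequivalent. If $W$ is finite, then $\kappa$ is at most the number of reflections. In general $\kappa\leq3^{e|S|}$, where $e$ is the degree of the field generated by the numbers $2\cos(\pi/m_{s,t})$ (see Section \ref{S2}).

\begin{thm}\label{main}
Let $\Gamma$ be any Coxeter graph, and suppose that $m_r\geq10^4\kappa$ for all $r\in R$. Let $Q\subseteq R$ be closed, and put $T_r=r^{m_r}$.
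\begin{description}
\item{(i)} The group $K(Q)$ has the presentation
\[
\langle\, T_r,\ r\in Q\mid T_rT_qT_r^{-1}=T_{q'}\ \text{ whenever }\ q'=r^{m_r}q\,r^{-m_r}\,\rangle\,.
\]
\item{(ii)} For each $r\in R$, the centralizer of $r$ in $K(Q)$ is generated by the $T_q$ such that $q\in Q$ commutes with $r$.
\end{description}
\end{thm}

The proof gives more than (i): a trivial product of powers of the $T_r$ can be reduced to the empty product without ever increasing the number of factors. Part (ii) says that the conjugation relations conceal nothing except commutations. This has the following homological expression, whose first half is an analogue of Tits' description \cite{Tits} of the abelianized pure Artin group.

\begin{corollary}\label{homology}
Under the hypotheses of Theorem \ref{main}, $H_1(K(Q),\Z)$ is free abelian on the $K(Q)$-conjugacy classes in $Q$, and $H_2(K(Q),\Z)$ is generated by the tori of the pairs $(T_q,T_r)$ with $q,r\in Q$ commuting.
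\end{corollary}

For $I\subseteq S$, let $\Sh_I$ be the Shephard group of the subgraph spanned by $I$, with the same exponents.

\begin{thm}\label{shephard}
Let $\Gamma$ be any Coxeter graph, and suppose that $m_r\geq N\geq10^4\kappa$ for all $r\in R$.
\begin{description}
\item{(i)} The natural map $\Sh_I\to\Sh$ is injective for every $I\subseteq S$.
\item{(ii)} One has $\Sh_I\cap\Sh_J=\Sh_{I\cap J}$ for all $I,J\subseteq S$.
\item{(iii)} Every nontrivial element of the kernel of $A\to\Sh$ has word length greater than $N/(3000\kappa)$.
\end{description}
\end{thm}

The same tools give a statement about arbitrary elements of $A$.

\begin{thm}\label{power}
Let $A$ be any Artin group, let $r\in R$ and let $g\in A$. There exists $n\geq1$ such that $r^n$ and $g^n$ either commute or freely generate a free group.
\end{thm}

The closest earlier result is due to Dahmani \cite{Dah}. Answering a question of Ivanov \cite{Iv}, he presented the normal closure of suitably large and divisible powers of Dehn twists in a mapping class group, and so also in a braid group. He obtains in addition a presentation by commutators alone, which we do not claim here. His theorem cannot be carried over to Artin groups through the surface representation of \cite{CP}, since that representation is not injective in general \cite{Waj}. Our argument is different from his, needs no divisibility, and gives a bound which for braid groups is quadratic in the number of strings. Finite families of large powers were treated by Koberda \cite{Ko} in mapping class groups and by Jankiewicz and Schreve \cite{JS} in several classes of Artin groups. Infinite Shephard groups have been studied, for restricted classes of graphs, by Goldman \cite{Go1,Go2}. For the power alternative in particular classes of Artin groups, see \cite{Mar,HMS}.

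We point out three limitations. First, Theorem \ref{main} concerns large exponents only, so it does not contain the theorem of \cite{CP} on squares. Some bound is needed. In the braid group on three strings with exponent at most $5$, the subgroup $K(R)$ has finite index \cite{Cox}, so it meets the centre and (ii) fails. We do not know whether the bound can be made independent of $\Gamma$. Second, Theorem \ref{power} falls short of the power alternative for arbitrary pairs. Third, we rely on a theorem from the recent preprint \cite{OAI}, namely Proposition \ref{input}(d) below.

In Section \ref{S2} we recall an action of $A$ on a category of complexes, which takes the place of the surface in \cite{CP}. In Section \ref{S3} we define, from dimensions of morphism spaces, a number which measures how much two complexes twist about an element of $R$. Section \ref{S4} interprets a product of powers as a disc with marked points. In Section \ref{S5} we regard twisting as a flow in this disc with a source at each marked point, and show that large sources cannot be absorbed in the interior. The theorems are deduced in Section \ref{S6}.

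\section{Representation by equivalences of a category}\label{S2}

Enlarge $\Gamma$ by adding, for each $I\subseteq S$, a vertex $f_I$ joined by an edge of label $3$ to each vertex of $S\setminus I$ and to no other vertex. The letters $i,j$ denote vertices of the enlarged graph in this section. We use its zigzag algebra, due to \cite{KS,HK} for simply laced graphs and to Heng and Licata \cite{HL} in general, in the form given in \cite[Section 2]{OAI}.

One has a fusion category $\mathcal C$ over $\C$, with a finite set $\Omega$ of simple objects, of positive dimensions $d_\al$. For $i\neq j$ there is an object $D_{ij}$ of dimension $2\cos(\pi/m_{i,j})$, which is the unit object if $m_{i,j}=3$. The zigzag algebra is a finite dimensional graded symmetric algebra with indecomposable projective modules $P_{i,\al}$, for $\al\in\Omega$. If $i\neq j$, the maps $P_{i,\al}\to P_{j,\be}$ have degree $1$ and form the space $\Hom_{\mathcal C}(\al,D_{ij}\otimes\be)$. There are no nonzero maps $P_{i,\al}\to P_{i,\be}$ for $\al\neq\be$. The endomorphisms of $P_{i,\al}$ are spanned by the identity and an element $\ep$ of degree $2$ and square zero. (If all labels are $2$, $3$ or $\infty$, then $\Omega$ has one element.)

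Let $\mathcal K$ be the homotopy category of bounded complexes of finitely generated graded projective modules. It has a cochain shift $[1]$, which lowers cochain degrees, and an internal shift $\langle1\rangle$. We write $\Hom(E,F)$ for the sum of the morphism spaces from $E$ to all shifts of $F$, and put
\[
h(E,F)=\dim\Hom(E,F)\,.
\]

\begin{prop}\label{input}
\begin{description}
\item{(a)} The group $A$ acts on $\mathcal K$, up to isomorphism of functors, by exact equivalences commuting with the shifts. The object $\sig_sE$ is the cone of the evaluation map $\bigoplus_\al\Hom(P_{s,\al},E)\otimes P_{s,\al}\to E$.
\item{(b)} For each object $H$ of $\mathcal C$ there is an additive functor $\Phi_H$, commuting with the action up to isomorphism, which sends $P_{i,\al}$ to the sum of the $P_{i,\be}$ over the simple summands $\be$ of $\al\otimes H$. It is adjoint to $\Phi_{H^*}$.
\item{(c)} There are traces $\tr:\Hom(E,E)\to\C$ such that $(\psi,\phi)\mapsto\tr(\psi\phi)$ is a perfect pairing of $\Hom(F,E)$ with $\Hom(E,F)$, and $\tr(\psi\phi)=\pm\tr(\phi\psi)$ for homogeneous maps. In particular $h(E,F)=h(F,E)$.
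\item{(d)} An element $g\in A$ satisfies $gP_{f_I,\al}\cong P_{f_I,\al}$ for all $\al$ if and only if $g\in A_I$.
\end{description}
\end{prop}

The action and the functors $\Phi_H$ are constructed in \cite[Section 2]{OAI}. The adjunction in (b) is given by the duality maps of $H$, and (c) is the usual duality for perfect complexes over a symmetric algebra. Part (d) is the stabilizer theorem of \cite{OAI}, stated there in Section 1.2 as $H(S,1)=A_X$. Our additional vertices do not affect it, because $gP_{f_I,\al}$ involves only the vertices of $S\cup\{f_I\}$. For $I=\emptyset$ it says that the action is faithful, extending results of \cite{KS,BT}.

We call the objects $gP_{i,\al}$ \demph{spherical}. The endomorphisms of a spherical object are spanned by $1$ and $\ep$, both of cochain degree $0$. If $E$ and $F$ are spherical and are not shifts of one another, then
\begin{equation}\label{sph}
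\psi\phi\in\C\ep\quad\text{and}\quad\phi\ep=\ep\phi=0\qquad\text{for }\phi\in\Hom(E,F),\ \psi\in\Hom(F,E).
\end{equation}
Indeed, the first statement holds because $E$ is not a summand of a shift of $F$, and the second follows from the first by (c).

A \demph{packet} is an object $E=\bigoplus_\al E_\al$ with $E_\al=gP_{i,\al}$, for some fixed $g$ and $i$. We identify two packets whose summands agree up to order, isomorphism and shifts. A packet is a \demph{curve} if one can take $i\in S$, and a \demph{basepoint} if one can take $i=f_\emptyset$. We put $F_I=\bigoplus_\al P_{f_I,\al}$ and $o=F_\emptyset$. Two packets $E,F$ \demph{cross} if $E\neq F$ and $h(E,F)\neq0$.

\begin{lemma}\label{packets}
Let $X$ be a curve, and let $E,F$ be packets.
\begin{description}
\item{(i)} If $E$ and $F$ have a common summand up to shift, then $E=F$.
\item{(ii)} If all composites $X_\al\to E\to F$ vanish for one $\al$, then they vanish for every $\al$. If $X$ crosses $E$, then $\Hom(X_\al,E)\neq0$ for every $\al$.
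\item{(iii)} $X$ crosses every basepoint.
\item{(iv)} If $X=\bigoplus_\al gP_{s,\al}$, then $\rho_X=g\sig_sg^{-1}$ depends only on $X$. Thus $\rho_{gX}=g\rho_Xg^{-1}$ for all $g\in A$.
\item{(v)} If $Y\neq X$ is a curve which does not cross $X$, then $\rho_XY=Y$. The elements $\rho_X$ and $\rho_Y$ commute, and their images in $W$ are distinct.
\end{description}
\end{lemma}

\Proof
Each $\Phi_HE_\al$ is a sum of summands of $E$, and each $E_\be$ occurs in it for a suitable $H$. This gives (i). A composite $\Phi_HX_\al\to E\to F$ is adjoint to a composite $X_\al\to\Phi_{H^*}E\to\Phi_{H^*}F$. This gives the first part of (ii), and the second is the case $E=F$.

For (iii) we may take the basepoint to be $o$, and represent $X$ by a minimal complex, that is, one whose differential has no invertible component. Its terms lie over $S$, so $X\neq o$. Each indecomposable term receives a one-dimensional space of maps from $o$, and the differential kills these maps. So $h(o,X)$ is the number of such terms.

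By Proposition \ref{input}(a), for every object $F$ there is an exact triangle
\begin{equation}\label{tri}
\bigoplus_\al\Hom(X_\al,F)\otimes X_\al\longrightarrow F\longrightarrow g\sig_sg^{-1}F\longrightarrow\ .
\end{equation}
So $X$ determines the action of $g\sig_sg^{-1}$ on isomorphism classes of objects, and (iv) follows from Proposition \ref{input}(d).

In (v), the triangle gives $\rho_XY=Y$, and commutation follows from (iv). Consider the real Grothendieck group of $\mathcal K$, with both shifts acting by $-1$, and its Euler form $\chi$. Put $e_t=\sum_\be d_\be[P_{t,\be}]$. Then $\chi(P_{s,\al},e_t)=-2d_\al\cos(\pi/m_{s,t})$. Hence $A$ acts on the span of the $e_t$, for $t\in S$, through the geometric representation of $W$, and $\chi$ restricts to a positive multiple of the usual bilinear form. The image of $\rho_X$ is the reflection in the root $ge_s$. Since $h(X,Y)=0$, the roots belonging to $X$ and $Y$ are orthogonal, so the reflections are distinct.
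\done

We now check the bound on $\kappa$. Normalize the form so that roots have square $2$. The coordinates of the roots and the values of the form lie in the ring $\mathcal O$ generated by the $2\cos(\pi/m_{s,t})$, a free $\Z$-module of rank $e$. Declare two reflections equivalent if their roots are congruent modulo $3\mathcal O$ up to sign. Such roots have product congruent to $\pm2$, while the roots of distinct commuting reflections are orthogonal. Thus $\kappa\leq3^{e|S|}$.

Fix an equivalence relation with $\kappa$ classes as in the definition of $\kappa$. The \demph{colour} of a curve $X$ is the class of the image of $\rho_X$ in $W$. The group $A$ permutes the colours and, by Lemma \ref{packets}(v), \emph{distinct curves of the same colour cross}.

\section{Twisting numbers}\label{S3}

The linear growth of $h$ under iterated spherical twists was exploited by Keating \cite{Ke}. Here we show that the constant term in this growth behaves like the relative twisting of two curves on a surface about a third.

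Fix a curve $X$, and write $\rho=\rho_X$ and $V_\al(E)=\Hom(X_\al,E)$. Since $\rho X_\al\cong X_\al[1]\langle2\rangle$, we have
\begin{equation}\label{shift}
V_\al(\rho^nE)\cong V_\al(E)[n]\langle2n\rangle\,.
\end{equation}
Put
\[
\Lambda(E,F)=\bigoplus_\al\Hom_\C(V_\al(E),V_\al(F))\,,\qquad\la(E,F)=\dim\Lambda(E,F)\,.
\]
Let $J(E,F)$ be the image of the map $\Hom(E,F)\to\Lambda(E,F)$ given by composition. We say that $J(E,F)$ is \demph{full} if it is all of $\Lambda(E,F)$. We have $J(F,G)\circ J(E,F)\subseteq J(E,G)$, and $\rho$ identifies $J(E,F)$ with $J(\rho E,\rho F)$.

\begin{lemma}\label{rank}
Let $E$ and $F$ be sums of spherical objects, none of which is a shift of an $X_\al$. Put $\la=\la(E,F)$. Then
\[
\dim J(E,\rho F)+\dim J(F,E)=\la\,,\qquad h(E,\rho F)-h(E,F)=2\dim J(E,\rho F)-\la\,.
\]
If $E$ is spherical and $\la(E,E)\neq0$, then $J(E,\rho E)$ is a hyperplane which contains no nonzero summand $\Hom_\C(V_\al(E),V_\al(\rho E))$.
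\end{lemma}

\Proof
Put $U=\bigoplus_\al V_\al(F)\otimes\Hom(E,X_\al)$, a space of dimension $\la$. The triangle (\ref{tri}) gives an exact sequence
\[
U\overset{\mu}{\longrightarrow}\Hom(E,F)\longrightarrow\Hom(E,\rho F)\overset{\partial}{\longrightarrow}U\overset{\mu}{\longrightarrow}\Hom(E,F)\,,
\]
where $\mu$ is composition. Under the trace pairings, $\mu$ is dual to the map $\Hom(F,E)\to\Lambda(F,E)$. So $\mu$ has rank $\dim J(F,E)$.

Apply $\Hom(X_\al,-)$ to (\ref{tri}). By (\ref{sph}), this identifies $V_\al(\rho F)$ with the subspace $V_\al(F)\otimes\ep$ of $V_\al(F)\otimes\Hom(X_\al,X_\al)$. Let $\phi\in\Hom(E,\rho F)$, and let $\sum v_k\otimes\psi_k$ be the $\al$-component of $\partial\phi$. Then $\phi$ sends $u\in V_\al(E)$ to $\sum v_k\otimes\psi_ku$, and $\psi_ku=\tr(\psi_ku)\,\ep/\tr(\ep)$. Thus the trace pairing gives an isomorphism $U\cong\Lambda(E,\rho F)$, respecting the summands, which takes ${\rm im}\,\partial=\ker\mu$ onto $J(E,\rho F)$. Both formulas follow.

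If $E=F$ is spherical, then $\mu(v\otimes\psi)=\tr(v\psi)\,\ep/\tr(\ep)$ by (\ref{sph}). So $\mu$ has rank one and is nonzero on each nonzero summand of $U$.
\done

\begin{lemma}\label{self}
If the packet $E$ crosses $X$, then $J(E,\rho^nE)$ is full for all $n\geq3$.
\end{lemma}

\Proof
Let $Y$ be one of the summands $E_\be$, and suppose that $\la=\la(Y,Y)\neq0$. By Lemma \ref{packets}(i), $Y$ is not a shift of any $X_\al$.

We first show that $\rho^nY$ is not a shift of $Y$ for $n\geq1$. We may suppose that $X_\al=P_{s,\al}$. By (\ref{shift}), the shift would be nontrivial. The terms of a minimal complex over a vertex $i\neq s$ are detected by maps to the simple modules over $i$. By (\ref{tri}) they are therefore the same, in the same degrees, for $Y$ and for $\rho^nY$. So there can be no such terms, and $Y$ has the form $P_{s,\al}\otimes M$ with differential $\ep\otimes\delta$. With suitable signs, $1\otimes\delta$ is an endomorphism of cochain degree $1$, and it is not null-homotopic unless $\delta=0$. Since $Y$ is spherical, $\delta=0$. Then $Y$ is a shift of $X_\al$, a contradiction.

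It now follows from (\ref{sph}) that
\begin{equation}\label{zero}
J(\rho^nY,Y)\circ J(Y,\rho^nY)=0\qquad(n\geq1).
\end{equation}

Next we show that $J(\rho Y,Y)=0$. Suppose that it contains an element $\xi$ with a component $\xi_\al\neq0$. The linear map $\zeta\mapsto\xi_\al\zeta_\al$ on $\Lambda(Y,\rho Y)$ has rank at least $\dim V_\al(Y)$, and it kills the hyperplane $J(Y,\rho Y)$. So $\dim V_\al(Y)=1$, and its kernel is that hyperplane. The kernel contains the summands indexed by $\Omega\setminus\{\al\}$, so these vanish by Lemma \ref{rank}. Thus $\la=1$. Composing translates of $\xi$, we find that $J(\rho^nY,Y)\neq0$ for all $n\geq0$. Lemma \ref{rank} then gives $h(Y,\rho^{n+1}Y)=h(Y,\rho^nY)-1$ for all $n\geq0$, which is absurd.

If $n\geq1$ and $J(\rho^nY,Y)=0$, then $J(Y,\rho^{n+1}Y)$ is full by Lemma \ref{rank}, and so $J(\rho^{n+1}Y,Y)=0$ by (\ref{zero}). By induction, $J(Y,\rho^nY)$ is full for all $n\geq2$. This is trivially true also if $\la=0$.

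Finally, let $Y'$ be a summand of $E$ other than $Y$. Since $\Hom(Y',Y)=0$, the space $J(Y,\rho Y')$ is full. Composing with the full space $J(\rho Y',\rho^nY')$, we see that $J(Y,\rho^nY')$ is full for $n\geq3$.
\done

For packets $E,F$ crossing $X$, we define the \demph{twisting number}
\[
t_X(E,F)=\lim_{n\to\infty}\frac{h(E,\rho^nF)-h(E,\rho^{-n}F)}{2\la(E,F)}\,.
\]

\begin{prop}\label{twist}
The limit exists. For packets $E,F,G$ crossing $X$, the following hold.
\begin{description}
\item{(i)} $t_{gX}(gE,gF)=t_X(E,F)=-t_X(F,E)$, and $t_X(E,\rho^nF)=t_X(E,F)+n$.
\item{(ii)} $|t_X(E,F)+t_X(F,G)-t_X(E,G)|\leq21$.
\item{(iii)} $h(E,F)\geq(|t_X(E,F)|-6)\,\la(E,F)$, and $\la(E,F)\geq h(X,E)\geq|\Omega|$.
\end{description}
\end{prop}

\Proof
Put $\la=\la(E,F)$, $f(n)=h(E,\rho^nF)$ and $j(n)=\dim J(E,\rho^nF)$. By Lemma \ref{rank},
\[
f(n)-f(n-1)=2j(n)-\la\,.
\]
Suppose that $j(p)\neq0$. By Lemma \ref{packets}(ii), $J(E,\rho^pF)$ has nonzero projection to every summand of $\Lambda(E,\rho^pF)$. Compose it on one side with the full space $J(\rho^{-3}E,E)$ and on the other with the full space $J(\rho^pF,\rho^{p+k}F)$, where $k\geq3$. These composites span $\Lambda(\rho^{-3}E,\rho^{p+k}F)$. Hence $j(n)=\la$ for all $n\geq p+6$.

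Since $f\geq0$, the function $j$ is neither identically $0$ nor identically $\la$. So there is a least $p$ with $j(p)\neq0$. The function $f$ has slope $-\la$ up to $p-1$, slope $\la$ from $p+5$ onwards, and slopes between $-\la$ and $\la$ in between. Thus the limit $t=t_X(E,F)$ exists, and
\begin{equation}\label{window}
p-1\leq-t\leq p+5\,.
\end{equation}
Part (i) follows from the definition and the symmetry of $h$. Also $f(0)$ is at least $\la$ times the distance from $0$ to $[p-1,p+5]$. This is the first inequality of (iii), and the others follow from Lemma \ref{packets}(ii).

By (\ref{window}), $J(E,\rho^nF)$ is full if $n\geq7-t$, and it is zero if $n<-5-t$. Choose integers $n<8-t_X(E,F)$ and $n'<8-t_X(F,G)$ such that $J(E,\rho^nF)$ and $J(F,\rho^{n'}G)$ are full. Then $J(E,\rho^{n+n'}G)$ is full, so $n+n'\geq-5-t_X(E,G)$. This is one of the two inequalities in (ii). The other follows by exchanging $E$ and $G$.
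\done

Let $X$ and $Y$ be curves which cross each other and cross a packet $E$. We write
\[
X<_EY\qquad\text{if}\qquad|t_X(E,Y)|>7\,.
\]
By Proposition \ref{twist}(iii),
\begin{equation}\label{behr}
X<_EY\quad\Longrightarrow\quad h(X,E)<h(Y,E)\,.
\end{equation}
In particular, $X<_EY$ and $Y<_EX$ never hold together. This is the analogue of Behrstock's inequality \cite{Beh}.

\begin{prop}\label{commuting}
Let $X$ and $Y$ be distinct curves which do not cross. Then $|t_X(x,\rho_Y^nx)|\leq21$ for every basepoint $x$ and every $n\in\Z$.
\end{prop}

\Proof
Put $u(n)=t_X(x,\rho_Y^nx)$. Since $\rho_YX=X$, Proposition \ref{twist} gives $u(-n)=-u(n)$ and $|u(kn)-ku(n)|\leq21k$ for $k\geq1$. So it suffices to prove that $u$ is bounded on $n\geq0$.

Iterating (\ref{tri}) gives maps $\eta:x\to\rho_Y^nx$ and $\theta:x\to\rho^mx$, for $m,n\geq0$. Their cones $C$ and $C'$ are iterated extensions of shifts of the $Y_\al$ and of the $X_\al$ respectively. Thus $\Hom(C',C)=0$, and $\eta$ induces an isomorphism on each $V_\al$. In particular $J(x,\rho_Y^nx)\neq0$, so $u(n)\geq-5$ by (\ref{window}).

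By (\ref{tri}) and (\ref{shift}) for the curve $Y$, there is an integer $B\geq1$ such that, for all $n\geq0$, the space $\Hom(x,\rho_Y^nx)$ lies in cochain degrees at most $B$. We may suppose that the $V_\al(x)$ lie in cochain degrees between $-B$ and $B$. Let $m>3B$, and suppose that a homogeneous map $\phi:\rho^mx\to\rho_Y^nx$ is nonzero on some $V_\al$. By (\ref{shift}), its cochain degree is at least $m-2B>B$. Hence $\phi\theta=0$, and $\phi$ factors through $C'$. Since $\Hom(C',C)=0$, we may then write $\phi=\eta\phi'$ with $\phi':\rho^mx\to x$. But $J(\rho^mx,x)=0$ by Lemmas \ref{rank} and \ref{self}, a contradiction.

Thus $J(x,\rho^{-m}\rho_Y^nx)=0$ for all $m>3B$, and $u(n)\leq3B+1$ by (\ref{window}).
\done

\begin{corollary}\label{bij}
The map $X\mapsto\rho_X$ is a bijection from the set of curves onto $R$.
\end{corollary}

\Proof
Suppose that $\rho_X=\rho_Y$ with $X\neq Y$. If $X$ crosses $Y$, then $1=t_X(Y,\rho_XY)=t_X(Y,Y)=0$. If not, then $t_X(o,\rho_Y^no)=n$ contradicts Proposition \ref{commuting}.
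\done

\section{Expressions and arcs in a disc}\label{S4}

An \demph{expression} of length $m$ is a sequence
\[
\mathbf w=\big((X_m,n_m),\dots,(X_1,n_1)\big),
\]
where the $X_j$ are curves and the $n_j$ are nonzero integers. (From now on a subscript on a curve is an index, and not a summand.) We put $g_j=\rho_{X_j}^{n_j}$ and $[\mathbf w]=g_m\cdots g_1$. As in \cite{CP}, there are two kinds of elementary operation, and neither changes $[\mathbf w]$.

An \demph{operation of type I} replaces adjacent terms $(X,n),(X,n')$ by $(X,n+n')$, or deletes both if $n+n'=0$. An \demph{operation of type II} is the replacement
\[
(Y,n'),(X,n)\quad\longrightarrow\quad(\rho_Y^{n'}X,n),(Y,n')
\]
of two adjacent terms, or its inverse. Expressions related by operations of type II are \demph{II-equivalent}. An expression is \demph{reduced} if no expression II-equivalent to it admits an operation of type I. Note that operations of type II can move any chosen term to either end of an expression without altering that term.

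Let $m\geq1$. We associate a disc to $\mathbf w$. Take a polygon with successive vertices $v_0,\dots,v_m$ and sides $e_j=[v_{j-1},v_j]$ and $e_0=[v_0,v_m]$, and triangulate it by diagonals. (If $m=1$, the polygon is the segment $e_0=e_1$.) For $j=1,\dots,m$, attach along $e_j$ a triangle $\Delta_j$ with third vertex $c_j$. The result is a polygon $\Pi$ made of $2m-1$ triangles. Now glue $[c_j,v_{j-1}]$ to $[c_j,v_j]$ for each $j$. We obtain a disc $D$ bounded by $e_0$, with $m$ interior marked points $c_j$. The glued sides form a \demph{slit} from each $c_j$ to the common image of the $v_j$.

We consider arcs in $D$ which are transverse to the slits and whose interiors avoid the vertices. A \demph{labelling} of such an arc assigns a curve to each of its pieces in $\Pi$, subject to two rules:

\smallskip
\noindent(a) if the arc leaves $\Pi$ through $[c_j,v_{j-1}]$ with label $Y$, it returns through $[c_j,v_j]$ with label $g_jY$, and conversely;

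\noindent(b) a piece ending at $c_j$ has label $X_j$.
\smallskip

\noindent Rule (a) transports labels along paths, and this transport is invariant under homotopy in the complement of the vertices. Transport around $c_j$ is by $g_j^{\pm1}$. A labelled arc is \demph{admissible} if its only self-intersections are finitely many transverse double points, off the slits, at each of which the two labels are distinct and do not cross.

\begin{lemma}\label{arcs}
Let $\gamma$ be an admissible arc starting at $c_i$.
\begin{description}
\item{(i)} If $\gamma$ ends at $c_j$ with $j\neq i$, then $\mathbf w$ is not reduced.
\item{(ii)} If $\gamma$ ends in the interior of $e_0$ with label $X$, then $\mathbf w$ is II-equivalent to an expression containing the term $(X,n_i)$.
\end{description}
\end{lemma}

\Proof
We first make $\gamma$ embedded. Let $p$ be the first double point met along $\gamma$, and let $\gamma_0$ be the initial segment from $c_i$ to $p$. Let $Y$ be the label of $\gamma_0$ at $p$, and $Y'$ the label of the other branch. Replace a short piece of that branch by a detour which runs along one side of $\gamma_0$, around $c_i$, and back along the other side. This removes $p$ and creates no new double point. It changes the transport along the branch by $\rho_Y^{\pm n_i}$, which fixes $Y'$. So all labels away from the detour are unchanged. By induction we may suppose that $\gamma$ is embedded.

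Fix a point $b$ in the interior of $e_0$, taking the end of $\gamma$ in case (ii). By a \emph{system} we mean $m$ embedded arcs from the marked points to $b$, disjoint except at $b$. A system defines an expression. Its terms are taken in the order in which the arcs arrive at $b$, and the term for the arc from $c_j$ consists of the label of that arc at $b$ and the exponent $n_j$. A system drawn inside $\Pi$ defines $\mathbf w$. Sliding one arc over an adjacent one performs an operation of type II. By Artin's description of the braid group, any two systems are related by such slides and isotopies (see \cite[Chapter 1]{Bir}).

In case (ii), we extend $\gamma$ to a system. In case (i), we choose a system in which the arcs from $c_i$ and $c_j$ are adjacent and, together with $\gamma$, bound a triangle containing no other marked point. These two arcs have the same label at $b$, so an operation of type I applies.
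\done

\section{The action of a reduced expression}\label{S5}

Fix a real number $L\geq100$. We say that a curve $Y$ is \demph{long} on a pair $ab$ of packets if it crosses both and $|t_Y(a,b)|>L$. The next lemma adapts the ordering of large projections used by Bestvina, Bromberg and Fujiwara \cite{BBF}, from whom we also take the idea of colouring.

\begin{lemma}\label{order}
Let $a,b,c$ be packets, and let $Y,Y'$ be curves which cross.
\begin{description}
\item{(i)} If $Y$ and $Y'$ are long on $ab$, then either $Y<_aY'$ and $Y'<_bY$, or $Y'<_aY$ and $Y<_bY'$.
\item{(ii)} If $Y$ is long on $ab$ and $ac$, and $Y'$ is long on $ab$ and $bc$, then $Y<_aY'$.
\item{(iii)} The curves of a given colour which are long on $ab$ are finite in number and are totally ordered by $<_a$. At most one of them is also long on both $ac$ and $bc$.
\end{description}
\end{lemma}

\Proof
If $Y$ is long on $ab$, then $Y<_aY'$ or $Y<_bY'$, since otherwise $|t_Y(a,b)|\leq7+7+21$. The same holds with $Y$ and $Y'$ exchanged, and (i) follows from (\ref{behr}).

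Suppose that (ii) fails, so that $Y'<_aY$ and $Y<_bY'$. Applying (i) or the remark above to $ac$ gives $Y<_cY'$, and applying it to $bc$ gives $Y'<_cY$. This contradicts (\ref{behr}).

Curves of the same colour cross, so by (i) and (\ref{behr}) those long on $ab$ are totally ordered by $<_a$, in the order of the integers $h(Y,a)$. These integers are at most $h(a,b)$, by Proposition \ref{twist}(iii). If two of the curves were long on all three pairs, then (ii) would order them in both ways.
\done

We come to the main step. The graph used in the proof is similar to a pattern of tracks in the sense of Dunwoody \cite{Dun}.

\begin{prop}\label{key}
Let $\mathbf w$ be a nonempty reduced expression with $|n_j|\geq100\kappa L$ for all $j$, and let $x$ be a basepoint. Then $\mathbf w$ is II-equivalent to an expression containing a term $(X,n)$ such that
\[
|t_X(x,[\mathbf w]x)|>L\,.
\]
In particular, $[\mathbf w]\neq1$.
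\end{prop}

\Proof
Put $x_0=x$ and $x_j=g_jx_{j-1}$. Attach the packet $x_j$ to the vertex $v_j$ of $\Pi$, and the packet $X_j$ to $c_j$. We use the same letter for a vertex and its packet, so that we may speak of a curve being long on an edge of $\Pi$. The element $g_j$ takes the packets at the ends of $[c_j,v_{j-1}]$ to those at the ends of $[c_j,v_j]$.

\medskip\noindent\emph{Step 1: a graph.}
A \emph{node} is a pair $(\Delta,Y)$, where $\Delta$ is a triangle of $\Pi$ and $Y$ is a curve which is long on at least one side of $\Delta$. Its \emph{valence} is the number of such sides. A \emph{link} is a pair $(e,Y)$, where $Y$ is long on the edge $e$. We identify the links $([c_j,v_{j-1}],Y)$ and $([c_j,v_j],g_jY)$. A link not on $e_0$ joins the two nodes on either side of it. This defines a finite graph.

Since $t_{X_j}(x_{j-1},x_j)=n_j$, the pair $(\Delta_j,X_j)$ is a node, of valence $1$. We call it a \emph{source}. For every other node $(\Delta,Y)$, the curve $Y$ crosses all three vertices of $\Delta$. This is clear unless $\Delta=\Delta_j$. In that case, a curve other than $X_j$ which does not cross $X_j$ is not long on $e_j$, by Proposition \ref{commuting}, and so gives no node.

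\medskip\noindent\emph{Step 2: paths in the graph give admissible arcs.}
On each edge $ab$ of $\Pi$, mark one interior point for each link $(ab,Y)$, in such a way that $h(Y,a)$ does not decrease as one moves from $a$ to $b$. Do this compatibly with the gluing. By Lemma \ref{order}(i) and (\ref{behr}), the marks of two crossing curves occur in the order $<_a$ as seen from $a$, and in the order $<_b$ as seen from $b$.

Consider a path in the graph, without repeated nodes, from a source to another source or to a link on $e_0$. When it passes through a node $(\Delta,Y)$, draw in $\Delta$ the segment joining the two marks concerned, with label $Y$. This segment cuts off one corner of $\Delta$. At a source, join the mark of $X_j$ on $e_j$ to $c_j$. We obtain a labelled arc in $D$, and segments in the same triangle have distinct labels.

We claim that two segments whose labels $Y,Y'$ cross are disjoint. If they cut off the same corner $a$, their marks occur in the same order $<_a$ on both sides. If they cut off different corners, they are disjoint by Lemma \ref{order}(ii). There remains the case where $Y'=X_j$ labels the segment of a source. If $Y$ is long on $[v_{j-1},c_j]$, then $Y<_{x_{j-1}}X_j$ by definition. Likewise, if $Y$ is long on $[v_j,c_j]$, then $Y<_{x_j}X_j$. So a segment cutting off $v_{j-1}$ or $v_j$ misses that of the source. No segment cuts off $c_j$. Indeed, both relations would then hold, so $|t_{X_j}(x_{j-1},Y)|$ and $|t_{X_j}(x_j,Y)|$ would be at most $7$, giving $|n_j|\leq35$. This proves the claim.

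After a small perturbation the arc is therefore admissible. Since $\mathbf w$ is reduced, Lemma \ref{arcs}(i) shows that the $m$ sources lie in different components of the graph. If one of these components contains a link on $e_0$, the Proposition follows from Lemma \ref{arcs}(ii). We suppose that none does, and derive a contradiction. Let $\mathcal G$ be the union of these $m$ components. \emph{From now on we consider only nodes and links of $\mathcal G$.}

\medskip\noindent\emph{Step 3: there are few nodes of odd valence.}
Let $\nu_k$ be the number of nodes of valence $k$. By Lemma \ref{order}(iii), we have $\nu_3\leq\kappa(2m-1)$. In a finite connected graph with valences $1$, $2$ and $3$, the number of nodes of valence $1$ exceeds the number of valence $3$ by at most $2$. Hence
\begin{equation}\label{count}
\nu_3\leq2\kappa m\,,\qquad\nu_1\leq\nu_3+2m\leq4\kappa m\,.
\end{equation}

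\medskip\noindent\emph{Step 4: a flow.}
The numbers $t_Y(a,b)$ are nearly conserved at each node, but we have no bound on the number of nodes of valence $2$. We therefore modify them so that they are conserved exactly at most nodes.

Let $(ab,Y)$ be a link. List the curves of the same colour as $Y$ which give links of $\mathcal G$ on $ab$, in the order $<_a$. Add $a$ at the beginning of the list and $b$ at the end. Let $Y^-$ and $Y^+$ be the entries just before and just after $Y$, and put
\[
\omega(ab,Y)=t_Y(Y^-,Y^+)\,.
\]
This changes sign when the edge is reversed. It is compatible with the gluing, since $g_j$ permutes the colours. By Lemma \ref{order}(i), both $|t_Y(a,Y^-)|$ and $|t_Y(Y^+,b)|$ are at most $7$. So, by Proposition \ref{twist}(ii),
\begin{equation}\label{close}
|\omega(ab,Y)-t_Y(a,b)|\leq56\,.
\end{equation}

Orient $\Pi$. For a node $(\Delta,Y)$, let $\dv(\Delta,Y)$ be the sum of $\omega$ over its links, with the sides oriented as in $\partial\Delta$. Each link occurs twice, with opposite orientations, so the sum of $\dv$ over all the nodes of $\mathcal G$, or of one of its components, is zero. At the $j$-th source, $|\dv|\geq|n_j|-56$. At any other node, the sum of $t_Y$ around $\partial\Delta$ has absolute value at most $21$, and a side on which $Y$ is not long contributes at most $L$. So (\ref{close}) gives $|\dv|\leq3L$ there. Let $z$ be the number of nodes, other than sources, at which $\dv\neq0$. Summing over each component in turn, we obtain
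\begin{equation}\label{sum}
\sum_{j=1}^m|n_j|\leq56m+3Lz\,.
\end{equation}

\medskip\noindent\emph{Step 5: the flow is conserved at most nodes.}
Fix a triangle $\Delta$, with vertices $a,b,c$, and a colour. Let $\mathcal G_a$ be the set of curves of this colour whose node in $\Delta$ belongs to $\mathcal G$, has valence $2$, and has its links on $ab$ and $ac$. Define $\mathcal G_b$ and $\mathcal G_c$ similarly. Call a curve \emph{odd} if its node in $\Delta$ has valence $1$ or $3$.

Apart from its two ends, the list on $ab$ consists of $\mathcal G_a$, $\mathcal G_b$ and some odd curves. By Lemma \ref{order}(ii), all of $\mathcal G_a$ precedes all of $\mathcal G_b$. The same applies on $ac$, with $\mathcal G_c$ in place of $\mathcal G_b$, and $\mathcal G_a$ occurs in the same order in the two lists.

Suppose that $Y\in\mathcal G_a$ is not the last element of $\mathcal G_a$, and is not adjacent to an odd curve in either list. Then, in both lists, $Y^+$ is the next element of $\mathcal G_a$, and $Y^-$ is the previous element of $\mathcal G_a$, or $a$ if there is none. Hence $\omega(ab,Y)=\omega(ac,Y)$, and $\dv(\Delta,Y)=0$.

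There are at most three last elements for each triangle and colour. Each link of a node of odd valence has at most two neighbours in its list. Using (\ref{count}), we get
\[
z\leq(\nu_1+\nu_3)+3\kappa(2m-1)+2(\nu_1+3\nu_3)\leq32\kappa m\,.
\]
By (\ref{sum}), some $j$ satisfies $|n_j|\leq56+96\kappa L<100\kappa L$. This is the required contradiction.
\done

\Remark The $W$-invariance of the colouring served only to ensure that each $g_j$ permutes the colours. If all exponents are even, the $g_j$ map trivially to $W$, and $\kappa$ may be replaced by the chromatic number of the commutation graph of the reflections. For the braid group on $n$ strings this is less than $n$, so for even exponents the bound is linear in $n$.

\section{Proofs of the theorems}\label{S6}

We identify curves with elements of $R$ by Corollary \ref{bij}. For $Q$ closed, a \demph{$Q$-expression} is an expression whose terms $(X,n)$ have $\rho_X\in Q$ and $n$ divisible by $m_{\rho_X}$. Both elementary operations preserve $Q$-expressions. Every element of $K(Q)$ has a $Q$-expression, and a shortest one is reduced. We take $L=100$ unless otherwise stated.

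\paragraph{Proof of Theorem \ref{main}.}
(i) A word in the $T_r$ is a $Q$-expression, and the elementary operations are consequences of the stated relations. Any word can be brought to a reduced expression by these operations. If the word represents the identity of $A$, that reduced expression is empty, by Proposition \ref{key}.

(ii) Let $r=g\sig_sg^{-1}=\rho_Y$, and put $x=go$. Then $h(x,Y)=|\Omega|$. Suppose that $k\in K(Q)$ is nontrivial and commutes with $r$. Then $kY=Y$, so $h(kx,Y)=|\Omega|$ also. If a curve $X$ crosses $Y$, then $|t_X(x,Y)|$ and $|t_X(Y,kx)|$ are at most $7$, by Proposition \ref{twist}(iii). Hence $|t_X(x,kx)|\leq35$.

Apply Proposition \ref{key} to a shortest $Q$-expression for $k$. The curve $X$ which it provides does not cross $Y$, so $\rho_X\in Q$ commutes with $r$. Moving the term $(X,n)$ to the right, we get $k=k'\rho_X^n$, where $k'$ has a shorter $Q$-expression and commutes with $r$. The result follows by induction.
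\done

\paragraph{Proof of Corollary \ref{homology}.}
Consider the $2$-complex of the presentation in Theorem \ref{main}(i). Its cellular boundary map in degree $2$ is that of the graph with vertex set $Q$ and an edge from $q$ to $T_rqT_r^{-1}$ for each pair $(r,q)$. The components of this graph are the $K(Q)$-conjugacy classes in $Q$, which gives $H_1$. The group $H_2(K(Q),\Z)$ is generated by the images of the closed paths in the graph. A closed path at $q$ spells an element $k$ centralizing $q$, and its $2$-cells fit together to form the torus of the commuting pair $(k,T_q)$. The class of this torus is additive in $k$. Now apply Theorem \ref{main}(ii).
\done

\begin{lemma}\label{parabolic}
Let $a\in A_I$, and let $X$ be a curve with $\rho_X\notin A_I$. Then $|t_X(o,ao)|\leq33$.
\end{lemma}

\Proof
We may suppose that $I\neq\emptyset$. By (\ref{tri}) and Proposition \ref{input}(d), $X$ crosses $F_I$. We have $h(o,F_I)=0$, and $h(F_I,ao)=0$ because $a$ fixes $F_I$. So $|t_X(o,F_I)|$ and $|t_X(F_I,ao)|$ are at most $6$, and the Lemma follows from Proposition \ref{twist}(ii).
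\done

We use two known facts on parabolic subgroups. By van der Lek \cite{vdL}, $A_I$ is the Artin group of the subgraph spanned by $I$, and $A_I\cap A_J=A_{I\cap J}$. By Blufstein and Paris \cite{BP}, a conjugate of some $A_J$ which is contained in $A_I$ is conjugate within $A_I$ to $A_{J'}$ for some $J'\subseteq I$. In particular, every element of $R\cap A_I$ is conjugate within $A_I$ to some $\sig_s$ with $s\in I$. So $\Sh_I=A_I/K(R\cap A_I)$.

\paragraph{Proof of Theorem \ref{shephard}.}
(i) Let $k\in K(R)\cap A_I$ be nontrivial. Apply Proposition \ref{key} to a shortest $R$-expression for $k$, with $x=o$. By Lemma \ref{parabolic}, the curve $X$ obtained has $\rho_X\in A_I$. Remove its term as in the proof of Theorem \ref{main}(ii). By induction, $k\in K(R\cap A_I)$.

(ii) Take an element of $\Sh_I\cap\Sh_J$. Among its lifts $a\in A_I$ and $b\in A_J$, choose a pair for which $k=ba^{-1}$ has an $R$-expression of least length. Suppose that $k\neq1$. Proposition \ref{key}, with $x=ao$, gives a term $(X,n)$ with $|t_X(ao,bo)|>100>33+33+21$. By Lemma \ref{parabolic}, $\rho_X$ lies in $A_I$ or in $A_J$. In the first case, move the term to the right and replace $a$ by $\rho_X^na$. In the second, move it to the left and replace $b$ by $\rho_X^{-n}b$. Either way the expression becomes shorter, a contradiction. Hence $a=b\in A_{I\cap J}$.

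(iii) By (\ref{tri}), $h(o,\sig_so)\leq3|\Omega|$. So $|t_X(go,g\sig_s^{\pm1}o)|\leq9$ for all $X$, $g$ and $s$, by Proposition \ref{twist}(iii). Hence $|t_X(o,ko)|\leq30\ell$ whenever $k$ has word length $\ell$. Now apply Proposition \ref{key} with $L=N/(100\kappa)$.
\done

\paragraph{Proof of Theorem \ref{power}.}
Let $r=\rho_X$, and suppose that no positive power of $g$ commutes with $r$. Replacing $g$ by a power, we may suppose that it preserves the colour of $X$. The curves $X_k=g^kX$, for $k\in\Z$, are distinct and have the same colour, so they cross pairwise.

We first bound their twisting numbers. Put $B=6+\max\{h(X_0,X_1),h(X_0,X_2)\}$, and let $k\neq0,1$. By Proposition \ref{twist}(iii), both $|t_{X_0}(X_k,X_{k-1})|$ and $|t_{X_0}(X_{-1},X_1)|$ are at most $B$. By (\ref{behr}) with $E=X_k$, one of the numbers
\[
|t_{X_0}(X_k,X_1)|\qquad\text{and}\qquad|t_{X_1}(X_k,X_0)|=|t_{X_0}(X_{k-1},X_{-1})|
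\]
is at most $7$. In either case $|t_{X_0}(X_k,X_1)|\leq2B+49$. Hence there is a constant $B'$ such that $|t_{X_i}(X_j,X_k)|\leq B'$ whenever $j,k\neq i$.

Let $U_i$ be the set of basepoints $x$ such that $X_i<_xX_j$ for all $j\neq i$. These sets are pairwise disjoint by (\ref{behr}). They are nonempty, since $\rho_{X_i}^no\in U_i$ for large $n$. Let $x\in U_j$ with $j\neq i$. Then $|t_{X_i}(x,X_j)|\leq7$, so $|t_{X_i}(x,X_k)|\leq B'+28$ for all $k\neq i$. Hence $\rho_{X_i}^nx\in U_i$ whenever $|n|>B'+35$.

Fix $n>B'+35$. By the ping-pong lemma, the elements $g^ir^ng^{-i}$, for $i\in\Z$, form a basis of a free group $F$. Conjugation by a nonzero power of $g$ shifts this basis and so acts nontrivially on the abelianization of $F$. Thus no such power lies in $F$. It follows that $\langle r^n,g\rangle=F\rtimes\langle g\rangle$ is free on $r^n$ and $g$. Taking a common power of $r^n$ and of the original element $g$ completes the proof.
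\done

\begin{thebibliography}{99}

\bibitem{Beh} J. Behrstock, Asymptotic geometry of the mapping class group and Teichm\"uller space, \emph{Geom. Topol.} 10 (2006).

\bibitem{BBF} M. Bestvina, K. Bromberg, K. Fujiwara, Constructing group actions on quasi-trees and applications to mapping class groups, \emph{Publ. Math. IH\'ES} 122 (2015).

\bibitem{Bir} J. Birman, \emph{Braids, links, and mapping class groups}, Ann. of Math. Studies 82, Princeton, 1974.

\bibitem{BP} M. Blufstein, L. Paris, Parabolic subgroups inside parabolic subgroups of Artin groups, \emph{Proc. Amer. Math. Soc.} 151 (2023), 1519--1526.

\bibitem{BT} C. Brav, H. Thomas, Braid groups and Kleinian singularities, \emph{Math. Ann.} 351 (2011).

\bibitem{Cox} H. S. M. Coxeter, Factor groups of the braid group, \emph{Proc. Fourth Canadian Math. Congress}, Toronto, 1959.

\bibitem{CP} J. Crisp, L. Paris, The solution to a conjecture of Tits on the subgroup generated by the squares of the generators of an Artin group, \emph{Invent. Math.} 145 (2001).

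\bibitem{Dah} F. Dahmani, The normal closure of big Dehn twists and plate spinning with rotating families, \emph{Geom. Topol.} 22 (2018).

\bibitem{Dun} M. Dunwoody, The accessibility of finitely presented groups, \emph{Invent. Math.} 81 (1985).

\bibitem{Go1} K. Goldman, CAT(0) and cubulations of Shephard groups, preprint, 2023.

\bibitem{Go2} K. Goldman, 2-dimensional Shephard groups, preprint, 2024.

\bibitem{HMS} M. Hagen, A. Martin, G. Sartori, Combination theorems for Wise's power alternative, arXiv:2503.20620.

\bibitem{HL} E. Heng, A. Licata, Stability conditions on Calabi--Yau categories associated to Coxeter groups, preprint, 2024.

\bibitem{HK} R. Huerfano, M. Khovanov, A category for the adjoint representation, \emph{J. Algebra} 246 (2001).

\bibitem{Iv} N. Ivanov, Fifteen problems about the mapping class groups, in \emph{Problems on mapping class groups and related topics}, Proc. Sympos. Pure Math. 74, 2006.

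\bibitem{JS} K. Jankiewicz, K. Schreve, Right-angled Artin subgroups of Artin groups, arXiv:2010.06046.

\bibitem{Ke} A. Keating, Dehn twists and free subgroups of symplectic mapping class groups, \emph{J. Topol.} 7 (2014).

\bibitem{KS} M. Khovanov, P. Seidel, Quivers, Floer cohomology, and braid group actions, \emph{J. Amer. Math. Soc.} 15 (2002).

\bibitem{Ko} T. Koberda, Right-angled Artin groups and a generalized isomorphism problem for finitely generated subgroups of mapping class groups, \emph{Geom. Funct. Anal.} 22 (2012).

\bibitem{vdL} H. van der Lek, \emph{The homotopy type of complex hyperplane complements}, thesis, Nijmegen, 1983.

\bibitem{Mar} A. Martin, The Tits alternative for two-dimensional Artin groups and Wise's power alternative, \emph{J. Algebra} 656 (2024).

\bibitem{OAI} OpenAI, Parabolic intersections in Artin groups, preprint, 23 September 2026, \texttt{github.com/openai/math}.

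\bibitem{Tits} J. Tits, Normalisateurs de tores I. Groupes de Coxeter \'etendus, \emph{J. Algebra} 4 (1966).

\bibitem{Waj} B. Wajnryb, Artin groups and geometric monodromy, \emph{Invent. Math.} 138 (1999).

\end{thebibliography}

\end{document}
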